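\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\h}{\mathfrak h}

\title{Syzygies of symplectic Steinberg modules\\ and integral cohomology of $\Sp_{2n}(\Z)$}
\author{Claude}
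\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Br\"uck--Patzt--Sroka found the relations between the integral apartment classes in the Steinberg module of $\Sp_{2n}(\Z)$. We extend their presentation by two further steps, to a partial resolution built from orthogonal decompositions of the lattice. It follows that $H_i(\Sp_{2n}(\Z);\St)$ vanishes, with integer coefficients, for $i\le 3$ and $n\ge i+1$. This bound on $n$ is optimal. The proof rests on a criterion, valid in every degree, which deduces exactness in all genera from a generation property in small genus. We verify this property up to genus four, using theta constants, Schottky's form and hyperelliptic curves with real branch points.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{symplectic lattice of genus $n$} is a free abelian group $V$ of rank $2n$ with a unimodular alternating form $\omega$. Its automorphism group $\Sp(V)\cong\Sp_{2n}(\Z)$ is the fundamental group of the moduli stack $\mathcal A_n$ of principally polarised abelian varieties. By Borel--Serre \cite{BS}, this group has virtual cohomological dimension $n^2$. Its cohomology near that degree is governed by the \emph{Steinberg module} $\St(V)$, the top reduced homology of the poset of nonzero isotropic subspaces of $V\otimes\Q$.

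Br\"uck--Patzt--Sroka \cite{BPS} gave a presentation of $\St(V)$ and deduced that $H^{n^2-1}(\Sp_{2n}(\Z);\Q)=0$ for $n\ge2$. They asked whether $H^{n^2-i}(\Sp_{2n}(\Z);\Q)=0$ whenever $n\ge i+1$. This rational question has recently been treated with automorphic forms \cite{Den1,Den2}. That method does not see torsion, and it does not describe the module $\St(V)$. The present article is about these two points. Our first result is the following.

\begin{thmAlph}\label{thmA}
Let $V$ have genus $n$, and let $0\le i\le 3$ and $r\ge0$. Then
\[
H_i\bigl(\Sp(V);\St(V)\otimes V^{\otimes r}\bigr)=0\qquad\text{if } n\ge i+r+1 .
\]
In particular, $H_i(\Sp(V);\St(V))=0$ for $i\le3$ and $n\ge i+1$.
\end{thmAlph}

No prime is inverted here. The bound $n\ge i+1$ cannot be lowered, because $H^{n^2-n}(\Sp_{2n}(\Z);\Q)\neq0$ for $n\le3$; see \cite[Table 1]{BPS}.

\subsection{Duality with integer coefficients}

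Write $\Gamma=\Sp(V)$. For an abelian group $M$, Borel--Serre duality takes the form of a long exact sequence
\[
\cdots\to H_i(\Gamma;\St(V)\otimes M)\to H^{n^2-i}(\Gamma;M)\to\widehat H^{n^2-i}(\Gamma;M)\to H_{i-1}(\Gamma;\St(V)\otimes M)\to\cdots,
\]
where $\widehat H^*$ is Farrell cohomology \cite[Chapter X]{Brown}. So Theorem~\ref{thmA} and the universal coefficient theorem give
\[
H^{n^2-i}(\Gamma;M)\cong\widehat H^{n^2-i}(\Gamma;M)\qquad\text{for } i\le3 \text{ and } n\ge i+1 .
\]
Since $\Gamma$ has no $p$-torsion for primes $p>2n+1$, we obtain
\[
H^{n^2-i}(\Sp_{2n}(\Z);\mathbb F_p)=0\qquad\text{for } i\le 3,\quad n\ge i+1,\quad p>2n+1 .
\]

\subsection{A partial resolution of $\St(V)$}

Concatenation of apartments defines products $\St(V_1)\otimes\St(V_2)\to\St(V_1\perp V_2)$. The associated \emph{bar complex} $B(V)$ has the terms
\[
B_p(V)=\bigoplus_{V=V_1\perp\dots\perp V_p}\St(V_1)\otimes\dots\otimes\St(V_p),\qquad 1\le p\le n .
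\]
The sum runs over the ordered orthogonal decompositions of $V$ into nonzero symplectic lattices. The differential is the alternating sum of the products of adjacent factors. Note that $B_1(V)=\St(V)$.

\begin{thmAlph}\label{thmB}
Let $V$ have genus $n\ge1$. Then $H_p(B(V))=0$ for $p<\min(n,5)$. In particular, for $n\ge5$ the sequence of $\Sp(V)$-modules
\[
B_5(V)\to B_4(V)\to B_3(V)\to B_2(V)\to\St(V)\to0
\]
is exact.
\end{thmAlph}

Exactness at $\St(V)$ is Gunnells' theorem that integral apartment classes generate \cite{Gun}. Exactness at $B_2(V)$ says that the relations between them come from genus at most two, which is the main content of the presentation in \cite{BPS}. Our proof reproves both statements. Exactness at $B_3(V)$ and at $B_4(V)$ is new.

\subsection{From small genus to all genera}

Let $W$ have genus $g$. Since $B_{g+1}(W)=0$, the group $H_g(B(W))$ consists of the cycles in $B_g(W)$. We call them \emph{top cycles}. They are combinations of tensors of elements of $\St(P)$ with $P$ of genus one, and $\St(P)$ is the group of formal sums of lines in $P$ with coefficient sum zero.

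\begin{definition}\label{def:small}
A set of lines in $W$ is \emph{small} if there is a basis $e_1,\dots,e_{2g}$ of $W$, not necessarily symplectic, such that each of these lines is spanned by some $e_j$ or some $e_j-e_k$. A top cycle is \emph{small} if the lines occurring in it form a small set.
\end{definition}

Theorem~\ref{thmB} is the combination of the next two results.

\begin{thmAlph}\label{thmC}
Let $c\ge1$. Assume that in each genus $1\le g\le c-1$ the group of top cycles is generated by small ones. Then $H_p(B(V))=0$ for every $V$, of any genus $n$, and all $p<\min(n,c)$.
\end{thmAlph}

\begin{thmAlph}\label{thmD}
Let $W$ have genus $1\le g\le4$. Then $H_g(B(W))$ is generated by small top cycles, and its $\Sp(W)$-coinvariants vanish.
\end{thmAlph}

The generators in Theorem~\ref{thmD} are geometric. Hyperelliptic curves of genus $g$ with real branch points form a cell of dimension $2g-1$. Its degenerations to products of elliptic curves correspond to the quadrangulations of a $(2g+2)$-gon, and together they yield a top cycle.

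\subsection{Connection to other work}

\subsubsection{Special linear groups}
The corresponding bar complex for $\SL_n$ was introduced by Miller--Nagpal--Patzt \cite{MNP}. Miller--Patzt--Wilson \cite{MPW} related its exactness to the connectivity conjecture of Rognes \cite{Rog}. Miller--Patzt--Putman \cite{MPP} explain how this exactness leads to integral vanishing results, and they prove it over $\Z$ in low degrees; see also \cite{CP,BMPSW}. Br\"uck--Miller--Piterman \cite{BMP} disproved Rognes' conjecture for several Euclidean number rings. They record that over $\Z$ it is known in rank at most four.

Charlton--Radchenko--Rudenko \cite{CRR} have proposed generators for the top homology in the linear case. Theorem~\ref{thmD} is a symplectic statement of the same kind, and Theorem~\ref{thmC} shows that such a generation statement implies exactness.

\subsubsection{Symplectic groups}
Pal \cite{Pal} constructed a projective resolution of the symplectic Steinberg module in all degrees. Theorem~\ref{thmB} is shorter, but it uses only decompositions of the lattice itself, and this is what the vanishing argument needs. The product on symplectic Steinberg modules is studied in \cite{MPalP,PP}.

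\subsubsection{Sources of the methods}
Filtering by the size of one coordinate goes back to Maazen \cite{Maa}, and it underlies \cite{CP,BMPSW,BPS}. Those articles construct retractions of links, with a separate analysis for each type of simplex. We apply the filtration to the Steinberg modules themselves and use a change-of-rings argument in place of the retractions. That argument is modelled on Levin's large homomorphisms \cite{Lev}. The affine strata of moduli spaces of curves that we use for Theorem~\ref{thmD} appear in Fontanari--Looijenga \cite{FL}.

\subsubsection{What remains open}
We do not prove integral vanishing in all codimensions. What is missing is the following.

\begin{question}\label{q}
Does Theorem~\ref{thmD} hold in every genus?
\end{question}

By Theorem~\ref{thmC} and the argument of Section~\ref{sec:A}, a positive answer would give $H_i(\Sp(V);\St(V))=0$ for all $i<n$. The bound $g\le4$ enters only through Lemma~\ref{lem:nonhyp}.

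\subsection{Structure of the paper}
Section~\ref{sec:prelim} introduces residues and bar constructions. Section~\ref{sec:ind} studies indecomposable abelian varieties of dimension at most four, and Section~\ref{sec:D} deduces Theorem~\ref{thmD}. Section~\ref{sec:C} proves Theorem~\ref{thmC}, using only Section~\ref{sec:prelim}, and then Theorem~\ref{thmB}. Section~\ref{sec:A} proves Theorem~\ref{thmA}.

\section{Preliminaries}\label{sec:prelim}

A \emph{line} in a symplectic lattice $V$ is a direct summand of rank one. A \emph{symplectic summand} is a subgroup $U$, possibly zero, on which $\omega$ is unimodular. Then $V=U\perp U^\perp$. We write $g(U)$ for its genus. For a line $w\subset V$, the quotient $w^\perp/w$ is a symplectic lattice of genus $g(V)-1$.

A chain complex is \emph{$m$-connective} if its homology vanishes in degrees less than $m$. We use the following form of the K\"unneth theorem. If two non-negatively graded complexes of free abelian groups are $m$- and $m'$-connective, their tensor product is $(m+m')$-connective, and its homology in degree $m+m'$ is $H_m\otimes H_{m'}$.

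\subsection{Products and residues}

Let $U$ have genus $g$. Then $\St(U)$ is the group of cycles in the free abelian group on the complete isotropic flags $L_1\subset\dots\subset L_g$ of $U\otimes\Q$. We put $\St(0)=\Z$. An orthogonal decomposition of $U\otimes\Q$ into planes $\langle a_j,b_j\rangle$ gives the \emph{apartment class}
\[
[a_1,b_1,\dots,a_g,b_g]=\sum_{\sigma\in S_g}\ \sum_{u_j\in\{a_j,b_j\}}\operatorname{sgn}(\sigma)\,(-1)^{\#\{j\,:\,u_j=a_j\}}\,
\bigl(\langle u_{\sigma(1)}\rangle\subset\langle u_{\sigma(1)},u_{\sigma(2)}\rangle\subset\cdots\bigr).
\]
By the Solomon--Tits theorem \cite{Sol}, these classes generate $\St(U)$. Moreover, an element of $\St(U)$ is determined by its coefficients at the flags opposite to any one fixed flag.

Concatenation of apartment classes is the restriction of the shuffle product of flags. So it defines an associative product, for orthogonal decompositions over $\Z$ or over $\Q$. It satisfies $xy=(-1)^{g(U_1)g(U_2)}yx$ for $x\in\St(U_1)$ and $y\in\St(U_2)$; see \cite{MPalP}.

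For a line $w\subset U$, define the \emph{residue}
\[
\partial_w\colon\St(U)\to\St\bigl((U\cap w^\perp)/w\bigr)
\]
by sending a flag to $L_2/L_1\subset\dots\subset L_g/L_1$ if $L_1=w\otimes\Q$, and to zero otherwise. The \emph{support} of $x\in\St(U)$ is the finite set of lines $w$ with $\partial_wx\ne0$. The formula for apartment classes shows that for $x\in\St(U_1)$ and $y\in\St(U_2)$,
\begin{equation}\label{eq:leibniz}
\partial_w(xy)=
\begin{cases}
(\partial_wx)\,y& \text{if } w\subset U_1,\\
(-1)^{g(U_1)}\,x\,(\partial_wy)&\text{if } w\subset U_2,\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\begin{lemma}\label{lem:residue}
Let $F\colon U\to\Z$ be a nonzero homomorphism.
\begin{enumerate}
\item If all lines in the support of $x\in\St(U)$ lie in $\ker F$, then $x=0$.
\item Let $w$ be a line with $F(w)\ne0$. Every element of $\St((U\cap w^\perp)/w)$ is the residue at $w$ of an element whose support consists of lines in $\ker F$ and possibly $w$.
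\end{enumerate}
\end{lemma}

\begin{proof}
Write $F=\omega(e,-)$ and choose a complete isotropic flag starting with $\langle e\rangle$. Every opposite flag starts with a line on which $F$ is nonzero. This proves the first item.

For the second, let $\vec w$ generate $w$. The rational plane $P=\langle e,\vec w\rangle$ is nondegenerate. Its complement $P^\perp$ is annihilated by $F$ and maps isomorphically to $((U\cap w^\perp)/w)\otimes\Q$. Regard the given element as $y\in\St(P^\perp)$. By \eqref{eq:leibniz}, the product $[e,\vec w]\cdot y$ has the required properties.
\end{proof}

\subsection{Bar constructions}

Fix a symplectic lattice $V$. A \emph{family on $V$} assigns an abelian group $X(U)$ to each symplectic summand $U$ of $V$. No functoriality is required. Families form a symmetric monoidal abelian category under
\[
(X\otimes Y)(U)=\bigoplus_{U=U_1\perp U_2}X(U_1)\otimes Y(U_2),
\]
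where the symmetry carries the sign $(-1)^{g(U_1)g(U_2)}$. The unit, written $\Z$, is concentrated at $U=0$.

By an \emph{algebra on $V$} we mean a commutative monoid $A$ in this category such that $A(0)=\Z$ and all $A(U)$ are free abelian. Let $A_+$ be its part in positive genus. For a right module $X$ and a left module $Y$, let $B(X,A,Y)$ be the normalised bar complex, with $X\otimes A_+^{\otimes p}\otimes Y$ in degree $p$. If $X$ or $Y$ is a complex, we take the total complex. We abbreviate $B(\Z,A,\Z)$ to $BA$. Recall that $B(\Z,A,A)$ and $B(A,A,\Z)$ are resolutions of $\Z$.

The Steinberg modules form an algebra $\St$, and $B(V)=(B\St)(V)$. For a set $I$ of lines in $V$, let $\St_I(U)\subset\St(U)$ consist of the elements with support in $I$. By \eqref{eq:leibniz}, this is a subalgebra. As all groups are free abelian, $B\St_I$ is a subcomplex of $B\St$. A top cycle is small exactly if it lies in $B\St_S$ for a small set $S$.

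\section{Indecomposable abelian varieties}\label{sec:ind}

In this section and the next, $W$ is a symplectic lattice of genus $1\le g\le4$. Let $\Gamma=\Sp(W)$, let $\Gamma(\ell)$ be its principal congruence subgroup of level $\ell$, and put $\Gamma'=\Gamma(8)$.

\subsection{Strata, tiles and chains}

Let $\h=\h(W)$ be the Siegel space of complex structures on $W\otimes\R$ that are polarised by $\omega$. An unordered orthogonal decomposition $d=\{W_1,\dots,W_r\}$ into nonzero symplectic summands gives a closed submanifold $\h_d=\prod_j\h(W_j)$. These submanifolds form a locally finite family.

A principally polarised abelian variety splits uniquely into indecomposable factors \cite[Section 3]{CG}. So every $\tau\in\h$ has a decomposition $d(\tau)$ such that $\tau\in\h_d$ if and only if $d(\tau)$ refines $d$. Let $\h(W)^\circ$ be the set of indecomposable points, and put
\[
\h_d^\circ=\{\tau: d(\tau)=d\}=\prod_j\h(W_j)^\circ .
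\]

Put $m=2g+2$. Let $\mathfrak H\subset\h(W)^\circ$ be the closed subset of Jacobians of double covers of $\mathbb P^1$ with $m$ branch points. The group $\Gamma(2)/\{\pm1\}$ acts freely on $\h(W)^\circ$, because an element of finite order in $\Gamma(2)$ splits $W$ into its $\pm1$-eigenlattices. By Torelli's theorem and the description of level-two structures through Weierstrass points \cite[Chapter IIIa]{Mum}, the quotient $\Gamma(2)\backslash\mathfrak H$ is a finite disjoint union of copies of $M_{0,m}$.

Let $\mathfrak R(W)\subset\mathfrak H$ be the preimage of $M_{0,m}(\R)$, that is, the locus where the branch points lie on a circle. Each component of $M_{0,m}(\R)$ is an open cell of dimension $2g-1$. So the same holds for $\mathfrak R(W)$.

\begin{definition}
A \emph{tile of type $d=\{W_1,\dots,W_r\}$} is a component of $\prod_j\mathfrak R(W_j)\subset\h_d^\circ$. It is an open cell of dimension $2g-r$.
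\end{definition}

In genus one, the tiles are the edges of the Farey tessellation. So a tile with $r=g$ is the flat associated to an integral symplectic basis.

Let $X=\Gamma'\backslash\h$ and let $X^*$ be its Satake compactification. Choose a finite semi-algebraic triangulation of $X^*$ that is invariant under $\Gamma/\Gamma'$ and for which $X$, the images of the $\h_d^\circ$ and the images of the tiles are unions of open simplices. Lift the open simplices of $X$ to $\h$.

For a locally closed union $Z\subset\h$ of open simplices, let $C(Z)$ be the complex of finite chains on these simplices. Faces that do not lie in $Z$ are omitted from the boundary. If $Z'\subset Z$ is closed, there is an exact sequence
\[
0\to C(Z')\to C(Z)\to C(Z\setminus Z')\to0 .
\]
If a subgroup $\Delta\subset\Gamma'$ preserves $Z$ and has finitely many orbits of simplices in it, then
\begin{equation}\label{eq:BM}
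H_*(C(Z))=H_*^{\BM}(\Delta\backslash Z;\Z[\Delta]).
\end{equation}
The right-hand side is Borel--Moore homology with coefficients in the local system of the covering. It does not depend on the triangulation, and it satisfies the K\"unneth formula.

\subsection{A Lefschetz theorem}

Call a semi-algebraic set $Y$ \emph{$k$-deep} if $H_j^{\BM}(Y;\mathcal E)=0$ for all $j<k$ and all local systems $\mathcal E$ of abelian groups. An open $k$-cell is $k$-deep. So is a smooth affine complex variety of dimension $k$, by Andreotti--Frankel \cite{AF} and Poincar\'e duality. If a closed subset of $Y$ and its complement are $k$-deep, then so is $Y$.

\begin{lemma}\label{lem:nonhyp}
The space $\Gamma'\backslash(\h(W)^\circ\setminus\mathfrak H)$ is $2g$-deep.
\end{lemma}

\begin{proof}
For $g\le3$, every indecomposable point is the Jacobian of a smooth curve \cite{OU}. In particular the space is empty for $g\le2$.

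Let $g\ge3$. The squares of the even theta constants $\theta_\mu$ are modular forms of weight one for $\Gamma'$ \cite{Igu72}. In a closed subvariety of $X^*$, the non-vanishing locus of a modular form of positive weight is affine.

At least two even theta constants vanish at each decomposable point, namely those whose characteristic is odd on both factors of a splitting. At least two vanish at each point of $X^*\setminus X$. Indeed, $2^{2g-2}$ of them vanish on the standard maximal boundary component, and $\Gamma$ permutes their zero sets. At the Jacobian of a smooth curve, the vanishing $\theta_\mu$ correspond to the even theta characteristics that have a nonzero section.

Let $g=3$. Such a characteristic exists exactly if the curve is hyperelliptic. So our space is $\{\prod_\mu\theta_\mu\neq0\}\subset X^*$, which is smooth and affine of dimension $6$.

Let $g=4$. Schottky's form $\Phi$ is a cusp form whose zero set in $\h$ is the closure of the Jacobian locus \cite{Igu81}. This closure consists of the Jacobians of smooth curves and all decomposable points. The set $\{\Phi\ne0\}\subset X^*$ is smooth and affine of dimension $10$. It remains to show that the locus $J\subset X$ of non-hyperelliptic Jacobians is $8$-deep.

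By the global and local Torelli theorems \cite{OS}, $J$ is smooth of dimension $9$. A hyperelliptic curve of genus four has ten vanishing even theta constants. A non-hyperelliptic one has at most one, since such a characteristic is a pencil of degree three that forces the canonical quadric to be a cone, and the pencil is then unique. Hence $J$ is the set of points of $X^*$ at which $\Phi$ vanishes and at most one $\theta_\mu$ vanishes. The open subsets
\[
U=\Bigl\{\Phi=0,\ \prod_\nu\theta_\nu\ne0\Bigr\}\quad\subset\quad U_\mu=\Bigl\{\Phi=0,\ \prod_{\nu\ne\mu}\theta_\nu\ne0\Bigr\}
\]
of $J$ are therefore smooth and affine of dimension $9$.

Put $Y_\mu=U_\mu\setminus U$, and let $\mathcal E$ be a local system on $J$. The exact sequence
\[
H^{\BM}_{j+1}(U;\mathcal E)\to H_j^{\BM}(Y_\mu;\mathcal E)\to H_j^{\BM}(U_\mu;\mathcal E)
\]
shows that the middle group vanishes for $j\le7$. The $Y_\mu$ are disjoint and closed in $J$, and their union is $J\setminus U$. So $H_j^{\BM}(J;\mathcal E)=0$ for $j\le7$.
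\end{proof}

The next lemma uses a standard cell decomposition for complexified real arrangements; compare \cite{BZ}.

\begin{lemma}\label{lem:nonreal}
The space $\Gamma'\backslash(\mathfrak H\setminus\mathfrak R(W))$ is $2g$-deep.
\end{lemma}

\begin{proof}
This space is a finite cover of $M_{0,m}\setminus M_{0,m}(\R)$. Write $M_{0,m}$ as the complement in $\C^{2g-1}$ of the hyperplanes $z_j=0$, $z_j=1$ and $z_j=z_k$. The real hyperplanes $y_j=0$ and $y_j=y_k$ cut $\R^{2g-1}$ into relatively open cones $\sigma$.

The points of $M_{0,m}$ with imaginary part in $\sigma$ form the product of $\sigma$ with the complement of a real hyperplane arrangement in $\R^{2g-1}$. This is a disjoint union of open cells of dimension $2g-1+\dim\sigma$. The cone $\{0\}$ gives $M_{0,m}(\R)$. Filtering the remaining cells and their lifts by $\dim\sigma$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:ind}
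The complex $C(\h(W)^\circ)$ is $(2g-1)$-connective. The group
\[
L(W)=H_{2g-1}\bigl(C(\h(W)^\circ)\bigr)
\]
is generated by the fundamental classes of the tiles of type $\{W\}$, and $L(W)_\Gamma=0$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:nonhyp} and~\ref{lem:nonreal} and by \eqref{eq:BM}, the complex $C(\h(W)^\circ\setminus\mathfrak R(W))$ is $2g$-connective. As $\mathfrak R(W)$ is closed in $\h(W)^\circ$ and is a disjoint union of open $(2g-1)$-cells, the first two claims follow.

The symmetric group permutes the components of $M_{0,m}(\R)$ transitively. So $\Gamma$ permutes the tiles of type $\{W\}$ transitively, and $L(W)_\Gamma$ is generated by the class $t$ of one tile.

Consider a tile containing the Jacobian of $y^2=x^m-1$. The automorphism $x\mapsto e^{2\pi i/m}x$ gives an element of $\Gamma$ that preserves this tile and acts on it by a cyclic shift of the labels. The tile is the quotient, by the connected group $\mathrm{PSL}_2(\R)$, of the space of cyclically ordered $m$-tuples on a circle. The shift commutes with this group, and it reverses the orientation because $m$ is even. Hence $2t=0$.

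Next consider the configurations in which $m-1$ points lie on the real circle in a fixed cyclic order and the last point lies in the closed upper half plane. They form a closed subset of $M_{0,m}$. It is a contractible $2g$-manifold whose boundary consists of $m-1$ components of $M_{0,m}(\R)$. Lifting it to $\mathfrak H$ shows that a signed sum of $2g+1$ tiles vanishes in $L(W)$. So an odd multiple of $t$ is zero, and $t=0$.
\end{proof}

\subsection{Closures of tiles}

\begin{lemma}\label{lem:closure}
Let $T$ be a tile. Its closure $\overline T$ in $\h$ is the union of $T$ and finitely many tiles of strictly finer type. There is a small set $S$ of lines in $W$ such that every $g$-dimensional tile in $\overline T$ is the flat of a symplectic basis whose lines lie in $S$.
\end{lemma}

\begin{proof}
The closure of a product is the product of the closures, and a union of small sets in the factors of a decomposition is small. So we may assume that $T$ has type $\{W\}$. It then parametrises curves with real branch points $x_1,\dots,x_m$ in cyclic order.

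The closure of the corresponding cell in $\overline M_{0,m}(\R)$ is an associahedron \cite{Dev}. Its open faces parametrise stable trees of real projective lines. Each is a product of components of spaces $M_{0,m'}(\R)$, one for each line of the tree.

The limiting double cover is of compact type exactly if every node of the tree has an odd number of marked points on either side. In this case all nodes are branch points. The Jacobian is then the product of the Jacobians of the double covers of the individual lines, branched at their special points. Otherwise the limit lies in the boundary of the Satake compactification; see \cite{Nam}.

The period map, with the marking by $W$, extends continuously from $T$ over the faces of compact type. It maps each open face onto a tile. As the associahedron is compact, these tiles make up $\overline T$. This proves the first claim.

For $1\le j\le g+1$, let $a_j$ be the class of the preimage of the arc $[x_{2j-1},x_{2j}]$. The covering is trivial over the complement of these arcs, and we orient the $a_j$ as the boundary of one sheet. Define $b_j$ in the same way from the arcs $[x_{2j},x_{2j+1}]$, with indices modulo $m$. Then $\sum a_j=\sum b_j=0$, and $a_1,b_1,\dots,a_g,b_g$ is a basis of $W$. So the partial sums
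\[
\alpha_j=a_1+\dots+a_j,\qquad\beta_j=b_1+\dots+b_j\qquad(1\le j\le g)
\]
also form a basis. Let $S$ be the set of lines spanned by these vectors and by their differences.

Take a circle that meets the real circle twice and has a positive even number of branch points on either side. It misses one of the two systems of arcs. So each of its lifts is homologous, up to sign, to a sum of cyclically consecutive $a_j$ or of cyclically consecutive $b_j$. Such a sum spans a line in $S$.

A $g$-dimensional tile in $\overline T$ comes from a tree in which every line has four special points $p_1,\dots,p_4$, in cyclic order. The corresponding Farey edge joins two classes. They are lifts of the circle separating $p_1,p_2$ from $p_3,p_4$ and of the circle separating $p_2,p_3$ from $p_4,p_1$. On a nearby smooth curve these are circles of the kind just considered.
\end{proof}

\section{Theorem D: Generators in small genus}\label{sec:D}

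For a locally closed union of simplices $Z\subset\h$, form the double complex
\[
K_{p,q}(Z)=\bigoplus_{W=W_1\perp\dots\perp W_p}C_q\bigl(Z\cap\h_{\{W_1,\dots,W_p\}}\bigr).
\]
The sum is over ordered decompositions into nonzero symplectic summands. The horizontal differential is the alternating sum of the inclusions obtained by merging adjacent summands. Write $K(Z)$ for the total complex. If $Z'\subset Z$ is closed, then $K(Z)/K(Z')=K(Z\setminus Z')$.

\begin{lemma}\label{lem:Kbar}
Taking the components with $p=g$ defines a $\Gamma$-equivariant isomorphism $H_{2g}(K(\h))\cong H_g(B(W))$.
\end{lemma}

\begin{proof}
The stabiliser of $d=\{W_1,\dots,W_p\}$ in $\Gamma'$ is the product of the level-eight subgroups of the $\Sp(W_j)$. It has finitely many orbits of simplices in $\h_d$, since each point of $\h$ is compatible with only finitely many decompositions.

By \eqref{eq:BM}, the homology of $C(\h_d)$ is that of the Borel--Serre bordification of $\h_d$ relative to its boundary. By \cite{BS}, it is concentrated in degree $g$, where it equals $\St(W_1)\otimes\dots\otimes\St(W_p)$. Under this identification, a tensor product of apartment classes is the fundamental class of the corresponding flat; see \cite{Gun}. Hence the inclusions between the $\h_d$ induce concatenation of apartments.

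The vertical homology of $K(\h)$ is therefore the complex $B(W)$, placed in the row $q=g$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:Kstratum}
If $Z\subset\h_d^\circ$ and $d$ has $r$ summands, then $H_k(K(Z))\cong H_{k-r}(C(Z))$, naturally in $Z$.
\end{lemma}

\begin{proof}
The decompositions that contribute are the ordered coarsenings of $d$, and each contributes all of $C(Z)$. So $K(Z)$ is the tensor product of $C(Z)$ with the complex of ordered partitions of an $r$-element set, graded by the number of blocks. The latter is the augmented chain complex of the barycentric subdivision of $\partial\Delta^{r-1}$, shifted up by two. Its homology is $\Z$, in degree $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $d=\{W_1,\dots,W_r\}$. By Proposition~\ref{prop:ind}, the K\"unneth formula and Lemma~\ref{lem:Kstratum}, the complex $K(\h_d^\circ)$ is $2g$-connective, and
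\[
H_{2g}(K(\h_d^\circ))\cong L(W_1)\otimes\dots\otimes L(W_r).
\]
This group is generated by the images of the groups $H_{2g}(K(T))\cong\Z$, for the tiles $T$ of type $d$. Its coinvariants under $\prod_j\Sp(W_j)$ vanish.

Let $\h^r\subset\h$ be the closed set of points with at least $r$ indecomposable factors. Thus $\h^1=\h$ and $\h^{g+1}=\emptyset$. By descending induction on $r$, each $K(\h^r)$ is $2g$-connective. So there are exact sequences of $\Gamma$-modules
\begin{equation}\label{eq:strata}
H_{2g}(K(\h^{r+1}))\to H_{2g}(K(\h^r))\to\bigoplus_{|d|=r}H_{2g}(K(\h_d^\circ))\to0 .
\end{equation}
Taking coinvariants is right exact, so $H_{2g}(K(\h))_\Gamma=0$. With Lemma~\ref{lem:Kbar}, this is the second claim of the theorem.

For every tile $T'$, the homology of $K(T')$ is concentrated in degree $2g$. By Lemma~\ref{lem:closure}, it follows that $K(\overline T\setminus T)$ is $2g$-connective. So $H_{2g}(K(\overline T))\to H_{2g}(K(T))$ is onto. If $T$ has $r$ factors, then $\overline T\subset\h^r$ and $\overline T\setminus T\subset\h^{r+1}$. Now \eqref{eq:strata} shows that $H_{2g}(K(\h))$ is generated by the images of the groups $H_{2g}(K(\overline T))$.

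Take a cycle of degree $2g$ in $K(\overline T)$. Each of its components with $p=g$ is a $g$-cycle on a finite disjoint union of $g$-dimensional tiles. It is therefore a combination of their fundamental classes. By Lemma~\ref{lem:closure}, these are tensors $[u_1,v_1]\otimes\dots\otimes[u_g,v_g]$ with all lines in one small set $S$. So Lemma~\ref{lem:Kbar} sends our cycle to a small top cycle.
\end{proof}

\begin{remark}
For $g=2,3,4$, the closure of a tile of type $\{W\}$ contains $3$, $12$ and $55$ flats, one for each quadrangulation of the $(2g+2)$-gon. For $g=2$, the resulting top cycle is a three-term relation between integral apartment classes, like relation (c) in \cite[Theorem B]{BPS}. The two-dimensional tiles in genus two give the relation $xy=-yx$.
\end{remark}

\section{Theorems C and B: A partial resolution}\label{sec:C}

Fix $c\ge1$ and put
\[
\mu(g)=\min(g,c),\qquad\nu(g)=\min(g,c-1).
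\]

\subsection{Change of rings}

Let $\pi\colon A'\to A$ be a morphism of algebras on a symplectic lattice. Define
\[
N=B(\Z,A',A),\qquad G=B(N,A',\Z).
\]
Thus $G$ is the sum of the families $(A'_+)^{\otimes s}\otimes A\otimes(A'_+)^{\otimes t}$, placed in degree $s+t$. Its differential is the alternating sum of the products of adjacent factors.

\begin{lemma}\label{lem:rings}
Assume that the following hold for every symplectic summand $W$, of genus $g$.
\begin{enumerate}
\item The complexes $BA'(W)$ and $BA(W)$ are $\mu(g)$-connective.
\item If $g\le c-1$, then $H_g(BA'(W))\to H_g(BA(W))$ is onto.
\end{enumerate}
Then $G(W)$ is $\nu(g)$-connective for every $W$.
\end{lemma}

\begin{proof}
Filter $G(W)$ by the genus of the factor $N$. The graded pieces are sums of complexes $N(W_1)\otimes BA'(W_2)$ with $W=W_1\perp W_2$. Since $\nu(g_1)+\mu(g_2)\ge\nu(g_1+g_2)$, it suffices to show that $N(W)$ is $\nu(g)$-connective. We use induction on $g$, starting from $N(0)=\Z$.

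Put $D=B(N,A,\Z)=B(\Z,A',B(A,A,\Z))$. The two augmentations give maps
\[
BA'\xleftarrow{\ \simeq\ }D\xrightarrow{\ \rho\ }BA,
\]
and the left one is a quasi-isomorphism. For $\pi=\mathrm{id}_A$, both maps are quasi-isomorphisms. By naturality, $\rho$ is therefore onto on homology wherever $B\pi$ is.

Let $D^j\subset D$ be the subcomplex in which the factor $N$ has genus at least $j$. Then $D^1=\ker\rho$ and $D^g(W)=N(W)$, and
\[
D^j(W)/D^{j+1}(W)=\bigoplus_{\substack{W=W_1\perp W_2\\ g(W_1)=j}}N(W_1)\otimes BA(W_2).
\]
The two assumptions and the long exact sequence of $\rho$ show that $D^1(W)$ is $\nu(g)$-connective. Put $Q=D^1(W)/N(W)$. In view of the exact sequence
\[
H_{p+1}(D^1(W))\to H_{p+1}(Q)\to H_p(N(W))\to H_p(D^1(W)),
\]
it remains to prove that $H_k(D^1(W))\to H_k(Q)$ is onto for $k\le\nu(g)$. By induction, the graded pieces of $Q$ are $(\nu(g_1)+\mu(g_2))$-connective, where $g_1,g_2\ge1$ and $g_1+g_2=g$.

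If $g\ge c$, then $\nu(g_1)+\mu(g_2)\ge c>\nu(g)$, and there is nothing to prove.

Let $g\le c-1$. Then all graded pieces of $Q$ are $g$-connective, so only $k=g$ matters. Their homology in degree $g$ is generated by classes $x\otimes y$, where $x\in N(W_1)$ is a cycle of degree $g_1$ and $y\in H_{g_2}(BA(W_2))$. By the second assumption, $y$ is the class of $\rho(\tilde y)$ for a cycle $\tilde y\in D(W_2)$.

As $A'$ and $A$ are commutative, the shuffle product makes $N$ a differential graded algebra that contains $A$ as a subalgebra. So $D$ is a differential graded left $N$-module. The product $x\cdot\tilde y$ is a cycle in $D^{g_1}(W)$, and its class modulo $D^{g_1+1}(W)$ is $x\otimes y$. It follows that these cycles generate $H_g(Q)$. They all lie in $D^1(W)$, which finishes the proof.
\end{proof}

\subsection{Filtering by height}

Let $V$ be a symplectic lattice of genus $n$ and let $F\colon V\to\Z$ be a homomorphism. The \emph{height} of a line is the absolute value of $F$ on a generator. Choose a well-order on the lines of $V$ for which the height is non-decreasing. We call a set $I$ of lines \emph{admissible} if, for some such $F$ and order, it is an initial segment that contains all lines of height zero. The set of all lines is admissible. The lines of an admissible set that lie in a symplectic summand form an admissible set of that summand.

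Fix $F$, the order and a line $w$ of positive height. Write $\St_{<w}$ and $\St_{\le w}$ for the subalgebras given by the corresponding initial segments, and put $\overline V=w^\perp/w$.

A \emph{lift} of a symplectic summand $\overline W\subset\overline V$ is a subgroup $W\subset w^\perp$ that maps isomorphically to $\overline W$. The lifts are exactly the symplectic summands of $V$ that lie in $w^\perp$. Lifts of orthogonal summands are orthogonal. Moreover, a lift of $\overline W_1\perp\overline W_2$ is the same as a pair of lifts of $\overline W_1$ and $\overline W_2$. So we obtain algebras on $\overline V$ by setting
\[
A'(\overline W)=\bigoplus_{W\text{ lift of }\overline W}\St_{<w}(W),\qquad A(\overline W)=\St(\overline W).
\]
Projection defines a morphism $\pi\colon A'\to A$, and
\begin{equation}\label{eq:lifts}
BA'(\overline W)=\bigoplus_{W\text{ lift of }\overline W}B\St_{<w}(W).
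\end{equation}
Let $G$ be the complex associated to $\pi$ in the previous subsection.

\begin{lemma}\label{lem:graded}
The quotient $B\St_{\le w}(V)/B\St_{<w}(V)$ is isomorphic to $G(\overline V)$, shifted up by one degree.
\end{lemma}

\begin{proof}
If $w\not\subset U$, then $\St_{\le w}(U)=\St_{<w}(U)$. If $w\subset U$, the second item of Lemma~\ref{lem:residue} gives an isomorphism
\[
\partial_w\colon\St_{\le w}(U)/\St_{<w}(U)\xrightarrow{\ \cong\ }\St\bigl((U\cap w^\perp)/w\bigr).
\]
The line $w$ lies in at most one summand of a decomposition $V=V_1\perp\dots\perp V_p$. So this decomposition contributes to the quotient only if $w\subset V_j$ for some $j$, and it then contributes
\[
\St_{<w}(V_1)\otimes\dots\otimes\St\bigl((V_j\cap w^\perp)/w\bigr)\otimes\dots\otimes\St_{<w}(V_p).
\]

Such decompositions correspond bijectively to the following data: a decomposition $\overline V=\overline V_1\perp\dots\perp\overline V_p$ in which only $\overline V_j$ is allowed to be zero, and a lift $V_k$ of $\overline V_k$ for each $k\ne j$. One recovers $V_j$ as the orthogonal complement of these lifts. This identifies the degree-$p$ part of the quotient with $G_{p-1}(\overline V)$.

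Multiply this identification by $(-1)^{g(V_1)+\dots+g(V_{j-1})}$ on the summand above. By \eqref{eq:leibniz}, it then commutes with each product of adjacent factors, and hence with the differentials.
\end{proof}

The next lemma is the only place where small sets are used.

\begin{lemma}\label{lem:lift}
Let $\overline W\subset\overline V$ be a symplectic summand of genus $g$. Every small top cycle in $BA(\overline W)$ is the image of a cycle in $BA'(\overline W)$.
\end{lemma}

\begin{proof}
Let $\bar e_1,\dots,\bar e_{2g}$ be a basis of $\overline W$ as in Definition~\ref{def:small}, and let $h>0$ be the height of $w$. By division with remainder, there are preimages $e_j\in w^\perp$ with $0\le F(e_j)<h$. They span a lift $W$ of $\overline W$. The lines spanned by the $e_j$ and by the $e_j-e_k$ have height less than $h$, so they precede $w$. Hence the isomorphism $\overline W\cong W$ carries the given cycle to a cycle in $B\St_{<w}(W)$.
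\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We prove by induction on $n$ that $B\St_I(V)$ is $\mu(n)$-connective, for every $V$ of genus $n$ and every admissible $I$. For $n=0$ there is nothing to show.

Let $n\ge1$, and let $I$ be admissible for $F$ and a given order. If $F=0$, then $I$ is the set of all lines, which is admissible for every $F$. So we may assume that $F\ne0$.

Let $I_0$ be the set of lines of height zero. In any decomposition of $V$, the map $F$ is nonzero on some summand. So $B\St_{I_0}(V)=0$, by the first item of Lemma~\ref{lem:residue}. Since supports are finite, the complex of an increasing union of initial segments is the union of their complexes. By transfinite induction, it suffices to show that
\[
B\St_{\le w}(V)/B\St_{<w}(V)
\]
is $\mu(n)$-connective for each line $w$ of positive height.

We check the assumptions of Lemma~\ref{lem:rings} for $\pi\colon A'\to A$. All symplectic summands of $\overline V$ have genus less than $n$. So the first assumption follows from \eqref{eq:lifts} and the induction hypothesis. The second follows from the hypothesis of the theorem and Lemma~\ref{lem:lift}. Hence $G(\overline V)$ is $\nu(n-1)$-connective. As $\nu(n-1)+1=\mu(n)$, Lemma~\ref{lem:graded} completes the induction.
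\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Theorem~\ref{thmD}, the hypothesis of Theorem~\ref{thmC} holds for $c=5$.
\end{proof}

\section{Theorem A: Integral vanishing}\label{sec:A}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Put $\lambda(n,r)=\max(0,\min(n-r,4))$ and $\Gamma=\Sp(V)$. We must show that
\[
H_i(\Gamma;\St(V)\otimes V^{\otimes r})=0\qquad\text{for } 0\le i<\lambda(n,r).
\]
We use induction on $n\ge1$, for all $r$ at once. Consider the hyperhomology spectral sequence
\[
E^1_{p,q}=H_q\bigl(\Gamma;B_p(V)\otimes V^{\otimes r}\bigr)\ \Longrightarrow\ \mathbb H_{p+q}\bigl(\Gamma;B(V)\otimes V^{\otimes r}\bigr).
\]
The group in question is $E^1_{1,i}$.

Let $p\ge2$. The group $\Gamma$ acts transitively on the ordered decompositions $V=V_1\perp\dots\perp V_p$ with given genera $n_1,\dots,n_p$, and the stabiliser is $\prod_j\Sp(V_j)$. As a module over this stabiliser, $V^{\otimes r}$ is a sum of modules $\bigotimes_jV_j^{\otimes r_j}$ with $\sum r_j=r$. We have $\sum_j\lambda(n_j,r_j)\ge\lambda(n,r)$. So Shapiro's lemma, the K\"unneth theorem and the induction hypothesis give
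\[
E^1_{p,q}=0\qquad\text{for } p\ge2 \text{ and } q<\lambda(n,r).
\]
Hence for $i<\lambda(n,r)$, no nonzero differential ends at the position $(1,i)$. None starts there either, so $E^1_{1,i}$ embeds in $\mathbb H_{i+1}(\Gamma;B(V)\otimes V^{\otimes r})$.

By Theorem~\ref{thmB}, this hyperhomology group vanishes if $i+1<\min(n,5)$. Since $i+1\le\min(n-r,4)$, the only remaining case is $r=0$ and $i+1=n\le4$. In this case $B(V)$ has homology only in degree $n$. Therefore
\[
\mathbb H_n(\Gamma;B(V))=H_n(B(V))_\Gamma,
\]
which is zero by Theorem~\ref{thmD}.
\end{proof}

\begin{thebibliography}{BMPSW24}

\bibitem[AF59]{AF} A.~Andreotti, T.~Frankel. The Lefschetz theorem on hyperplane sections. \emph{Ann. of Math.} 69 (1959).

\bibitem[BZ92]{BZ} A.~Bj\"orner, G.~M.~Ziegler. Combinatorial stratification of complex arrangements. \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem[BS73]{BS} A.~Borel, J.-P.~Serre. Corners and arithmetic groups. \emph{Comment. Math. Helv.} 48 (1973).

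\bibitem[Bro82]{Brown} K.~S.~Brown. \emph{Cohomology of groups}. Springer, 1982.

\bibitem[BMPSW24]{BMPSW} B.~Br\"uck, J.~Miller, P.~Patzt, R.~J.~Sroka, J.~C.~H.~Wilson. On the codimension-two cohomology of $\SL_n(\Z)$. \emph{Adv. Math.} 451 (2024).

\bibitem[BMP26]{BMP} B.~Br\"uck, J.~Miller, K.~I.~Piterman. Counterexamples to Rognes' connectivity conjecture. arXiv:2612.16744.

\bibitem[BPS23]{BPS} B.~Br\"uck, P.~Patzt, R.~J.~Sroka. A presentation of symplectic Steinberg modules and cohomology of $\Sp_{2n}(\Z)$. arXiv:2306.03180.

\bibitem[CRR25]{CRR} S.~Charlton, D.~Radchenko, D.~Rudenko. Multiple polylogarithms and the Steinberg module. Preprint, 2025.

\bibitem[CP17]{CP} T.~Church, A.~Putman. The codimension-one cohomology of $\SL_n\Z$. \emph{Geom. Topol.} 21 (2017).

\bibitem[CG72]{CG} C.~H.~Clemens, P.~A.~Griffiths. The intermediate Jacobian of the cubic threefold. \emph{Ann. of Math.} 95 (1972).

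\bibitem[Den26a]{Den1} T.~Deng. Vanishing near the virtual cohomological dimension of $\SL_n(\Z)$. arXiv:2610.39960.

\bibitem[Den26b]{Den2} Vanishing near the virtual cohomological dimension of $\Sp_{2n}(\Z)$. Sequel to \cite{Den1}, arXiv:2612.33425.

\bibitem[Dev99]{Dev} S.~L.~Devadoss. Tessellations of moduli spaces and the mosaic operad. \emph{Contemp. Math.} 239 (1999).

\bibitem[FL08]{FL} C.~Fontanari, E.~Looijenga. A perfect stratification of $\mathcal M_g$ for $g\le5$. \emph{Geom. Dedicata} 136 (2008).

\bibitem[Gun00]{Gun} P.~E.~Gunnells. Symplectic modular symbols. \emph{Duke Math. J.} 102 (2000).

\bibitem[Igu72]{Igu72} J.~Igusa. \emph{Theta functions}. Springer, 1972.

\bibitem[Igu81]{Igu81} J.~Igusa. On the irreducibility of Schottky's divisor. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 28 (1981).

\bibitem[Lev80]{Lev} G.~Levin. Large homomorphisms of local rings. \emph{Math. Scand.} 46 (1980).

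\bibitem[Maa79]{Maa} H.~Maazen. \emph{Homology stability for the general linear group}. Thesis, Utrecht, 1979.

\bibitem[MNP20]{MNP} J.~Miller, R.~Nagpal, P.~Patzt. Stability in the high-dimensional cohomology of congruence subgroups. \emph{Compos. Math.} 156 (2020).

\bibitem[MPP26]{MPalP} J.~Miller, U.~Pal, P.~Patzt. Comodule algebras and the cohomology of symplectic groups. arXiv:2611.25190.

\bibitem[MPP25]{MPP} J.~Miller, P.~Patzt, A.~Putman. Homological vanishing for the Steinberg representation II: reductive groups and integral conjectures. arXiv:2509.01559.

\bibitem[MPW23]{MPW} J.~Miller, P.~Patzt, J.~C.~H.~Wilson. On rank filtrations of algebraic K-theory and Steinberg modules. Preprint, 2023.

\bibitem[Mum84]{Mum} D.~Mumford. \emph{Tata lectures on theta II}. Birkh\"auser, 1984.

\bibitem[Nam73]{Nam} Y.~Namikawa. On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform. \emph{Nagoya Math. J.} 52 (1973).

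\bibitem[OS80]{OS} F.~Oort, J.~Steenbrink. The local Torelli problem for algebraic curves. In \emph{Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers}, 1980.

\bibitem[OU73]{OU} F.~Oort, K.~Ueno. Principally polarized abelian varieties of dimension two or three are Jacobian varieties. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 20 (1973).

\bibitem[Pal26]{Pal} U.~Pal. A projective resolution of the symplectic Steinberg module. arXiv:2605.06499.

\bibitem[PP26]{PP} U.~Pal, S.~Payne. A Hopf algebra action on the cohomology of moduli of abelian varieties. arXiv:2611.25187.

\bibitem[Rog92]{Rog} J.~Rognes. A spectrum level rank filtration in algebraic K-theory. \emph{Topology} 31 (1992).

\bibitem[Sol69]{Sol} L.~Solomon. The Steinberg character of a finite group with BN-pair. In \emph{Theory of finite groups}, Benjamin, 1969.

\end{thebibliography}
\end{document}
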